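\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bV}{\mathbf V}
\newcommand{\bU}{\mathbf U}
\newcommand{\bT}{\mathbf T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\HH}{\mathbb H}
\newcommand{\ab}{|\cdot|}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\GL}{\operatorname{GL}}

\title{The $\ell$-modular local theta correspondence\\ beyond banal characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the odd primes $\ell\neq p$ for which Howe duality holds modulo $\ell$ for all symplectic--even orthogonal dual pairs of given dimensions over a $p$-adic field: they are those not dividing an explicit integer. For metaplectic and unitary pairs the same condition is sufficient, and it is necessary outside one explicit family. The primes obtained need not be banal for either group.
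\end{abstract}

\section*{Introduction}

Howe duality says that the Weil representation of a dual pair matches irreducible representations of its two members bijectively. For complex representations of $p$-adic pairs of type I, it is a theorem of Waldspurger, Gan--Takeda and Gan--Sun \cite{Wa,GT,GS}. Modulo a prime $\ell$ it can fail. The subject of this paper is the set of primes at which it does.

\paragraph{The setting.} Let $F$ be a $p$-adic field with residual cardinality $q$. Let $E$ be $F$ or a quadratic extension, with residual cardinality $q_E$. Let $R$ be an algebraically closed field of odd characteristic $\ell\neq p$. Let $(G,H)=(U(W),U(V))$ be a symplectic--orthogonal or unitary dual pair, with $n=\dim_EW$ and $m=\dim_EV$. If one group is odd orthogonal, the other is replaced by its metaplectic cover, and in that case only we assume $p\neq2$.

Let $\omega$ be the Weil representation over $R$, and write $\pi\otimes\Theta(\pi)$ for its largest $\pi$-isotypic quotient. As in \cite{Tr}, the theta correspondence \emph{holds over $R$} if the following are true in both directions:
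\begin{itemize}
\item[] (Fin) $\Theta(\pi)$ has finite length;
\item[] (Irr) its cosocle $\theta(\pi)$ is irreducible or zero;
\item[] (Uni) $\theta(\pi)\simeq\theta(\pi')\neq0$ implies $\pi\simeq\pi'$.
\end{itemize}

\paragraph{Earlier work.} Trias \cite{Tr} proved that the correspondence holds for all $\ell$ outside a non-explicit finite set, and gave a counter-example for $\mathrm{SL}_2$ with $\ell\mid q-1$. He conjectured that it holds for strongly banal $\ell$, meaning that the order of $q_E$ modulo $\ell$ exceeds twice the larger dimension. Droschl \cite{Dr1} proved this conjecture. Both works rest on the irreducibility of a theta lift of the trivial representation to the double of the larger group.

\paragraph{The criterion.} Put $\eta=1,-1,0$ according as $W$ is orthogonal, symplectic or unitary, and put
$$\kappa=m-n+\eta .$$
Exchanging the groups changes the sign of $\kappa$. We label them so that $\kappa\geq0$, and so that $W$ is symplectic if $E=F$ and $\kappa=0$. Let $\varrho=\lfloor n/2\rfloor$ if $\kappa>0$, and $\varrho=\lfloor n/2\rfloor+1$ if $\kappa=0$. If $E/F$ is unramified quadratic, let $c_k=q^k-(-1)^k$. Otherwise let $c_k=q^k-1$ for even $k$ and $c_k=1$ for odd $k$. Define
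$$A=\prod_{j=1}^{\varrho}\bigl(q_E^{\kappa+j}-1\bigr),\qquad B=\prod_{k=\kappa+1}^{m}c_k .$$
Let $e$ be the order of $q_E$ modulo $\ell$, and let $f$ be the least $k\geq1$ with $\ell\mid c_k$. Then $f\in\{e,2e\}$, and $\ell\mid c_k$ if and only if $f\mid k$.

\begin{theorem}\label{thm1}
If $\ell\nmid\gcd(A,B)$, the theta correspondence holds over $R$ for every dual pair of the given type and dimensions.
\end{theorem}

\begin{theorem}\label{thm2}
Suppose $\ell\mid\gcd(A,B)$, and exclude the case where $f=e$ and $e\mid\kappa$. Then the correspondence fails over $R$ for some dual pair of the given type and dimensions.
\end{theorem}

For a symplectic--even orthogonal pair, $\kappa$ is odd and $f$ is even, so the excluded case does not arise.

\begin{corollary}
The theta correspondence holds over $R$ for all symplectic--even orthogonal pairs of given dimensions if and only if $\ell\nmid\gcd(A,B)$.
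\end{corollary}

For example, it holds for all pairs $(\mathrm{Sp}_{2r},\mathrm O_{2r+2})$, with $r\geq1$ fixed, if and only if $e\geq r+2$. Strong banality asks for $e>4r+4$. When $r\geq2$ the value $e=2r$ is allowed, and such primes are banal for neither group. In general the number of factors of $A$ depends only on the smaller group.

We do not know the exact answer for metaplectic and unitary pairs with $f=e$ dividing $\kappa$, where only Theorem \ref{thm1} applies. We do not treat $\ell=2$ or quaternionic pairs.

\paragraph{The method.} The induction on Jacquet modules is that of \cite{GT,Tr}, supplemented by the two-step derivative of Atobe--M\'inguez \cite{AM}. However, we double the \emph{smaller} group. The relevant module is then a submodule $\cR$ of a degenerate principal series $I$, and usually not a quotient. (Over $\mathbb C$, the quotients of $I$ are studied in \cite{Dr2}.) The main point is that a K\"unneth formula and a conservation inequality allow linear forms to be extended from $\cR$ to $I$. At non-banal primes an obstruction remains. It is carried by representations of small rank, which we control by adapting ideas of Howe \cite{Ho}.

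\paragraph{Organisation of the paper.} Section 1 contains preliminaries and Section 2 studies degenerate principal series modulo $\ell$. Theorem \ref{thm1} is proved in Section 3 and Theorem \ref{thm2} in Section 4. The appendix establishes (Fin) for all the pairs considered. It is independent of Sections 2--4 and is used throughout.

\section{Preliminaries for the theta correspondence}

\subsection{Notations}

Let $\ab$ be the absolute value of $E$. Fix $q^{1/2}\in R$, and take $q_E^{1/2}=q$ if $E/F$ is unramified. Write $\HH$ for the hyperbolic plane and $r(W)$ for the Witt index. Fix an isotropic flag $(X_j)$ in $W$. The stabiliser of $X_j$ is $P_j=(\GL_j\times G^{(j)})\ltimes\mathcal N_j$, where $G^{(j)}=U(W-\HH^j)$. Its modulus is $|\det|^{n-j-\eta}$.

The symbols $\times$, $\rtimes$ and $\mathfrak r_j$ denote normalised induction and Jacquet functors, whereas $\Ind$ is unnormalised. We write $[x,y]$ for the character of $\GL_{y-x+1}$ contained in $\ab^x\times\dots\times\ab^y$. A representation $\Delta$ of $\GL_j$ \emph{occurs in} $\pi$ if some $\Delta\otimes\pi_0$ is a subquotient of $\mathfrak r_j(\pi)$. Metaplectic covers are left implicit.

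We use Casselman duality and the basic finiteness properties of parabolic functors (\cite[II.3, II.5]{Vi}, \cite[\S1.4]{Tr}). We also use the MVW involution \cite[\S3.4]{Tr}. Composed with the contragredient, it gives an exact contravariant functor $Y\mapsto Y^\dagger$ on representations of finite length, which fixes the irreducible ones.

\subsection{Weil data and Kudla's filtration}

In the spirit of \cite{SZ}, a \emph{datum} $\bV$ is a space $V$ of the type opposite to $W$, together with the following.
\begin{itemize}
\item If $E\neq F$: a character $\chi_\bV$ of $E^\times$ restricting to $\varepsilon_{E/F}^{\dim V}$ on $F^\times$.
\item If $W$ is orthogonal: a twisting character $(\chi_\bV\circ\mathrm{spin})\det^i$ of the orthogonal groups, with $\chi_\bV^2=1$.
\item If $W$ is symplectic: nothing. Here $\chi_\bV$ is the discriminant character, multiplied by the genuine Weil character when $\dim V$ is odd.
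\end{itemize}
A datum defines a Weil representation $\omega_{W,\bV}$ for every $W$. Sums of data correspond to tensor products, and the MVW involution exchanges $\omega_{W,\bV}$ and $\omega_{W,-\bV}$. We say $\pi$ \emph{lifts to} $\bV$ if it is a quotient of $\omega_{W,\bV}$. It then also lifts to $\bV\oplus\HH$ \cite[\S5.1]{Tr}.

The data with a given $\chi_\bV$ form two Witt towers, which we call \emph{opposite}. Put $\mu_\bV=\chi_\bV\ab^{\dim V/2}$, and call two data \emph{congruent} if they have the same $\mu$. By the definition of $f$, the character $\chi_\bV\ab^{k/2}$ is of the kind allowed in dimension $\dim V-k$ if and only if $f\mid k$. In particular, the dimensions of congruent data are congruent modulo $f$.

For a pair $(W,\bV)$, with $\kappa$ of either sign, put
$$a=\tfrac{1+\kappa}2,\qquad b=\tfrac{1-\kappa}2 .$$
In normalised formulas, representations of general linear factors of Levi subgroups of $G$ are written after division by $\chi_\bV$, and similarly for $H$. Kudla's filtration \cite[\S4.2]{Tr} of $\mathfrak r_k(\omega_{W,\bV})$ has pieces $J^i$, for $0\leq i\leq\min(k,r(V))$, induced from
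$$[a,a+k-i-1]\otimes C_c^\infty(\GL_i)\otimes\omega_{W-\HH^k,\bV-\HH^i}.$$
The piece $J^k$ is a submodule. For the Jacquet modules of $H$, replace $a$ by $b$.

\subsection{The doubling method}\label{sec:doubling}

Let $G_N$ be the split group of Witt index $N$ of the same type as $G$. Put $I_N(\mu)=\Ind_{P_N}^{G_N}(\mu\circ\det)$. For $\mu=\chi\ab^{k/2}$ put $\mu^*=\chi\ab^{N-\eta-k/2}$, so that $I_N(\mu)^\dagger=I_N(\mu^*)$. Let $\cR_N(\bV)$ be the space of $U(V)$-coinvariants of $\omega_{\HH^N,\bV}$. By Rallis' theorem, valid over $R$ \cite[\S4.1]{Tr}, evaluation at $0$ gives an embedding
$$\cR_N(\bV)\subset I_N(\mu_\bV).$$

Suppose $W=W_0\oplus\HH^t$, and put $G_0=U(W_0)$ and $N=n-t$. Then $G\times G_0\subset G_N$. We twist the action of $G_0$ once and for all by $\chi_\bV^{-1}\circ\det$, a character which is the same for $\mu_\bV$ and $\mu_\bV^*$. Then $\omega_{\HH^N,\bV}$ restricts to $\omega_{W,\bV}\otimes\omega_{W_0,-\bV}$. By \cite[\S4.1]{Tr}, $I_N(\mu)$ has a filtration whose pieces are, up to that twist,
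\begin{equation}\label{eq:filt}
\Ind_{P_{t+j}\times P_j}^{G\times G_0}\bigl(\mu\otimes\mu\otimes C_c^\infty(G_0^{(j)})\bigr),\qquad 0\leq j\leq r(W_0).
\end{equation}
The piece $j=0$ is a submodule.

Now take $t=0$, so that this submodule is $C_c^\infty(G)$. For irreducible $\pi,\pi'$ put
$$\Pi=\pi\otimes\pi'^\vee,\qquad h(Y)=\dim\Hom_{G\times G}(Y,\Pi).$$
We say $\pi$ is \emph{on the boundary} of $I_n(\mu)$ at $j\geq1$ if it is a quotient of $\Ind_{P_j}^G(\mu\otimes C_c^\infty(G^{(j)}))$. For $\mu=\mu_\bV$, Casselman duality and $\dagger$ then give
\begin{equation}\label{eq:bd}
\pi\hookrightarrow[b-j,b-1]\rtimes\tau\quad\text{for some irreducible }\tau .
\end{equation}
For $\mu_\bV^*$, replace $b$ by $a$. If $\pi$ or $\pi'$ is not on the boundary, a non-zero map $I_n(\mu)\to\Pi$ is non-zero on $C_c^\infty(G)$. In that case $h(I_n(\mu))\leq\delta_{\pi,\pi'}$.

Put $d(\pi,\sigma)=\dim\Hom(\omega,\pi\otimes\sigma)$. Contracting over $\sigma$ gives
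\begin{equation}\label{eq:S}
S(\pi,\pi'):=\sum_\sigma d(\pi,\sigma)\,d(\pi',\sigma)\leq h(\cR_n(\bV)).
\end{equation}
Given (Fin), the correspondence holds if and only if $S(\pi,\pi')\leq\delta_{\pi,\pi'}$ for all $\pi,\pi'$.

Note that $f=1$ only when $E/F$ is unramified and $\ell\mid q+1$. So if $f\geq2$, the norm one group $E^1$ has pro-order prime to $\ell$.

\begin{lem}\label{lem:n1}
If $n\leq1$, then $h(\cR_n(\bV))\leq\delta_{\pi,\pi'}$. If moreover $f\geq2$, each $\Theta(\pi)$ is irreducible or zero.
\end{lem}

\begin{proof}
Here $G$ is compact abelian with a cyclic Sylow $\ell$-subgroup. So $I_n=C_c^\infty(G)$ is a sum of uniserial bimodules with distinct tops $\pi\otimes\pi^\vee$, which gives the first claim.

If $f\geq2$, then $\omega=\bigoplus\pi\otimes\Theta(\pi)$. So $\Theta(\pi)$ has a non-degenerate invariant pairing with its MVW twist. By the first claim this pairing is unique up to a scalar. It therefore factors through any irreducible quotient of $\Theta(\pi)$, which must then be $\Theta(\pi)$ itself.
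\end{proof}

\subsection{A K\"unneth formula}

\begin{lem}\label{lem:K}
Let $Y_1,Y_2$ be smooth representations of $G\times\Gamma$, and let $Y=(Y_1\otimes Y_2)_\Gamma$. Let $\pi_1,\pi_2$ be irreducible with $\Hom_G(Y_i,\pi_i)=0$ for $i=1,2$. Then $\Ext^k_{G\times G}(Y,\pi_1\otimes\pi_2)=0$ for $k=0,1$.
\end{lem}

\begin{proof}
The space $\Ext^k_{G\times G}(Y_1\otimes Y_2,\pi_1\otimes\pi_2)$ is dual to
$$\bigoplus_{i+j=k}H_i(G,Y_1\otimes\pi_1^\vee)\otimes H_j(G,Y_2\otimes\pi_2^\vee).$$
This is zero for $k\leq1$. So an extension of $Y$ by $\pi_1\otimes\pi_2$ splits uniquely over $Y_1\otimes Y_2$. By uniqueness the splitting is $\Gamma$-invariant, so it descends to $Y$.
\end{proof}

The lemma applies, with $\Pi$ as target, to $\cR_n(\bU)$ when neither $\pi$ nor $\pi'$ lifts to $\bU$. It also applies to the pieces $j\geq1$ of \eqref{eq:filt} when neither is on the boundary.

\section{Degenerate principal series modulo $\ell$}

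\subsection{Complementary data}

The tower opposite to $\bV$ contains a datum of dimension $2(N-\eta)-\dim V$ exactly when $r(V)<N$. We call it the \emph{complement} $\bV^c$. It satisfies $\mu_{\bV^c}=\mu_\bV^*$. For a submodule $Y\subset I_N(\mu^*)$, let $Y^\perp$ be the kernel of $I_N(\mu)\to Y^\dagger$.

\begin{prop}\label{prop:compl}
If $r(V)\geq N$, then $\cR_N(\bV)=I_N(\mu_\bV)$. Otherwise $\cR_N(\bV)=\cR_N(\bV^c)^\perp$, so that $I_N(\mu_\bV)/\cR_N(\bV)\simeq\cR_N(\bV^c)^\dagger$.
\end{prop}

\begin{proof}
In characteristic zero this is the structure theorem of \cite{KR,KS,Sw,Ya}; see \cite[\S5.1]{SZ}. All the objects are defined over the ring $\mathcal O$ of Witt vectors of $R$. Let $\cR_{\mathcal O}$ be the image of $\omega_{\mathcal O}$ in $I_{\mathcal O}$. The composite
$$(\omega_R)_H\twoheadrightarrow\cR_{\mathcal O}\otimes R\to I_N(\mu_\bV)$$
is injective by Rallis' theorem over $R$. Hence $\cR_{\mathcal O}$ is saturated and reduces to $\cR_N(\bV)$. Saturated submodules which are orthogonal complements over the fraction field remain so modulo $\ell$.
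\end{proof}

The next lemma is a modular form of one half of the conservation relation of \cite{SZ}.

\begin{lem}\label{lem:cons}
Suppose $n\geq1$, $f\geq2$ and $r(W)<e$. Let $\bV,\bV'$ lie in opposite towers, with $\dim V+\dim V'\leq2(n-\eta)$. Then no irreducible $\pi$ lifts to both.
\end{lem}

\begin{proof}
We may assume equality. If $\pi$ lifts to both, the trivial representation lifts to $\mathbf Y=\bV\oplus(-\bV')$. By (Fin) and \eqref{eq:S}, $\cR_n(\mathbf Y)$ has a non-zero $G\times G$-invariant form $\lambda$. The complement of $\mathbf Y$ is the zero datum. So $\cR_n(\mathbf Y)$ is the kernel of the $G_n$-invariant form on $I=I_n(\ab^{n-\eta})$.

The group $G$ is generated by unipotent elements, involutions and copies of $E^1$. Hence $\Ext^1_{G\times G}(1,1)=\Hom(G\times G,R)=0$, and $\lambda$ extends to $I$. The trivial representation is on the boundary of $I$ at $j$ only if $\ab^{n-\eta}=\ab^{n-j-\eta}$, which is excluded by $j<e$. So the $G\times G$-invariant forms on $I$ are the multiples of the $G_n$-invariant one. These vanish on $\cR_n(\mathbf Y)$, a contradiction.
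\end{proof}

\subsection{Rank}\label{sec:rank}

In the rest of this section $f\geq2$. Let $Z_k\subset\mathcal N_k$ be the subgroup acting trivially on $X_k^\perp$. Its characters $\psi_\gamma$ are indexed by the forms $\gamma$ on $X_k$ of the same type as $V$. Let $\bT$ be a datum of dimension $k\leq r(W)$, and let $\gamma\simeq T$. By the Stone--von Neumann theorem, for any smooth $Y$,
$$Y_{Z_k,\psi_\gamma}=\omega_{W-\HH^k,\bT}\otimes D_\bT Y$$
as a representation of $G^{(k)}\ltimes\mathcal N_k$, where $D_\bT Y$ is a representation of $G^{(k)}$. These Fourier--Jacobi functors are exact and satisfy $D_{\bT'}D_\bT=D_{\bT\oplus\bT'}$.

In the mixed model, $D_\bT\omega_{W,\bV}$ is compactly induced from $\omega_{W-\HH^k,\bV\ominus\bT}$ along $U(V\ominus T)\subset U(V)$. It is zero if $T$ does not embed in $V$. Taking coinvariants gives
\begin{equation}\label{eq:D}
D_\bT\cR_N(\bV)=\cR_{N-k}(\bV\ominus\bT),\qquad D_\bT I_N(\mu)=I_{N-k}(\mu/\mu_\bT).
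\end{equation}
The second formula is the first applied to $\bV\oplus\HH^{je}$ with $j$ large.

The \emph{rank} of $Y\neq0$ is the largest $k=\dim T$ with $D_\bT Y\neq0$. Put $k_0=2$ if $W$ is orthogonal and $k_0=1$ otherwise. Call $Y$ \emph{small} if it is zero or has rank $k\leq r(W)-k_0$.

Suppose $Y$ is small of rank $k$, and $\dim T=k$. Then the subgroup $Z_{k_0}$ of $G^{(k)}$ acts trivially on $D_\bT Y$. The quotient of $G^{(k)}$ by the normal closure of $Z_{k_0}$ is a finite abelian $2$-group or $E^1$. So $D_\bT Y$ is a direct sum of characters, and each of these can be absorbed into the twist of $\bT$. We call $\bT$ a \emph{type} of $Y$ if $D_\bT Y$ contains the trivial character. Every non-zero small $Y$ has a type.

We record three facts. The first follows from \eqref{eq:D} and Frobenius reciprocity.
\begin{enumerate}
\item[(R1)] Every type $\bT$ of a small submodule of $I_N(\mu)$ has $\mu_\bT=\mu$. For such $\bT$, the invariants of $D_\bT I_N(\mu)$ form a line, namely $D_\bT\cR_N(\bT)$.
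\item[(R2)] If $\bV^\pm$ are complementary and both of dimension $N-\eta$, then $\cR_N(\bV^+)\cap\cR_N(\bV^-)$ is small. Indeed, for $\eta\neq1$ no space of dimension $N$ embeds in both $V^\pm$. For $\eta=1$ and $\dim T=N-1$, the $D_\bT\cR_N(\bV^\pm)$ are distinct characters.
\item[(R3)] The unnormalised Jacquet module of $I_N(\mu)$ along $P_1$ is built from $\mu\otimes I_{N-1}(\mu)$ and $\mu^*\otimes I_{N-1}(\mu\ab^{-1})$. By Kudla's filtration, that of $\cR_N(\bU)$ is built from $\mu_\bU\otimes\cR_{N-1}(\bU)$ and, if $U$ is isotropic, a quotient of $\mu_\bU^*\otimes\cR_{N-1}(\bU-\HH)$.
\end{enumerate}

\begin{lem}\label{lem:types}
Let $\bU$ have dimension $u=N-\eta-s$ with $s\geq0$. If $s>0$, assume $e\nmid s+i$ for $1\leq i\leq r(U)$. Then every type of a small composition factor of $\cR_N(\bU)$ is congruent to $\bU$. If moreover $u\leq N$ and $u<f$, then $\cR_N(\bU)$ is irreducible.
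\end{lem}

\begin{proof}
Let $\bT$ be such a type. Put $\bU'=\bU\ominus\bT$ and $N'=N-\dim T$. The trivial representation is a subquotient of $\cR_{N'}(\bU')$, and $\mu_{\bU'}^*=\mu_{\bU'}\ab^s$.

Suppose $\mu_{\bU'}\neq1$. By (R3), $\mu_{\bU'}\ab^s=1$, so $s>0$, and the trivial representation is a subquotient of $\cR_{N'-1}(\bU'-\HH)$. Repeat this argument. Since $N'\geq\dim U'$, it stops at some step $1\leq i\leq r(U)$ with $\mu_{\bU'}\ab^{-i}=1$. Then $e\mid s+i$, a contradiction. So $\mu_\bT=\mu_\bU$.

Under the additional assumptions, no factor can have rank less than $u$. Only one has rank $u$, because $D_\bU\cR_N(\bU)$ is a line.
\end{proof}

\begin{lem}\label{lem:stable}
Let $\dim U=u\leq r(W)$, and let $\pi\otimes\sigma$ be an irreducible quotient of $\omega_{W,\bU}$. Suppose $\sigma$ is not on the boundary of the degenerate principal series obtained by doubling $H'=U(U)$. Then $D_\bU\pi\neq0$.
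\end{lem}

\begin{proof}
By Proposition \ref{prop:compl}, this degenerate principal series is the whole space of $G$-coinvariants of $\omega_{W,\bU}\otimes\omega_{W,-\bU}$. The map from it to $\sigma\otimes\sigma^\vee$ obtained by contracting over $\pi$ is therefore non-zero on $C_c^\infty(H')$.

In the mixed model, consider the $P_u$-submodule
$$\omega^\circ=C_c^\infty(\operatorname{Iso}(X_u,U))\otimes\omega_{W-\HH^u,\bU},$$
where $\operatorname{Iso}$ denotes linear isomorphisms. The group $H'$ acts freely and properly on them, so the matrix coefficients of $\omega^\circ$ span $C_c^\infty(H')$. Hence $\omega^\circ$ has non-zero image in $\pi\otimes\sigma$. Finally, $Z_u$ acts on $\omega^\circ$ only through forms isometric to $U$.
\end{proof}

The next proof uses Howe's device of comparing two parabolic subgroups.

\begin{lem}\label{lem:ext}
Let $\bU^\pm$ lie in opposite towers and have the same dimension $u\leq r(W)-k_0$. Let $\pi^\pm$ be irreducible, lifting to $\bU^\pm$, with $D_{\bU^\pm}\pi^\pm\neq0$. Then $\Ext^1_G(\pi^-,\pi^+)=0$.
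\end{lem}

\begin{proof}
An extension $\cE$ of $\pi^-$ by $\pi^+$ is small of rank $u$, and its types are $\bU^\pm$. If $u=0$, it is a sum of characters. So let $u\geq1$.

Let $j\in\{u,u+1\}$, and let $\gamma$ be a form of rank $u$ on $X_j$. As a representation of $G^{(j)}\ltimes\mathcal N_j$, the space $\cE_{Z_j,\psi_\gamma}$ is a sum of copies of the Weil representations attached to $\bU^+$ and $\bU^-$. These two are distinguished by the class of $\gamma$ or, if $W$ is orthogonal, by the character $\det$ of $G^{(j)}\neq1$. For $v\in\cE$, let $v_\gamma^+$ be the $\bU^+$-component of its image. Define
$$\cE_j=\{v\in\cE : v_\gamma^+=0\text{ for all forms }\gamma\text{ of rank }u\text{ on }X_j\}.$$
This subspace is $P_j$-stable.

For $\gamma$ non-degenerate on $X_u$, the mixed model writes $v_\gamma^+$ as a function on the set of rank $u$ extensions $\tilde\gamma$ of $\gamma$ to $X_{u+1}$, with values $v_{\tilde\gamma}^+$. Hence $\cE_{u+1}\subset\cE_u$. Conversely, suppose $v_{\tilde\gamma}^+\neq0$. The stabiliser of $v$ in $\GL(X_{u+1})$ is open, so we may move $\tilde\gamma$ until its radical is not in $X_u$. Then $v\notin\cE_u$.

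Thus $\cE_u=\cE_{u+1}$. This subspace is stable under $P_u$ and $P_{u+1}$, which generate $G$. It does not contain $\pi^+$. It is non-zero, since it contains the $\bU^-$-part of the $P_u$-submodule of $\cE$ supported on non-degenerate forms. So $\cE=\pi^+\oplus\cE_u$.
\end{proof}

\subsection{Comparing $I_N(\mu)$ and $I_N(\mu^*)$}

\begin{prop}\label{prop:M}
Suppose $f=2e$, $0<s<e$ and $N-\eta<2e-s$, with $N\geq2$ and with $N$ even if $\eta=-1$. Let $\mu=\chi\ab^{(N-\eta+s)/2}$, where $\chi$ is the character of a datum of dimension $N-\eta+s$. Then there is a map $I_N(\mu^*)\to I_N(\mu)$ such that every composition factor of its cokernel is some $\cR_N(\bU)$, with $\mu_\bU=\mu^*$ and $\dim U=N-\eta-s$.
\end{prop}

\begin{proof}
No datum of dimension at most $N-\eta$ has character $\mu$. So by (R1), $I_N(\mu)$ has no non-zero small submodule. The data of dimension at most $N-\eta$ with character $\mu^*$ are the $\bU$ of the statement. They satisfy $r(U)<e-s$, so $\cR_N(\bU)$ is irreducible by Lemma \ref{lem:types}.

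\emph{Small factors.} The modules $I_N(\mu)$ and $I_N(\mu^*)$ have the same composition factors. By \eqref{eq:D} and (R3), a type of a small factor has character $\mu$ or $\mu^*$, so it is one of the $\bU$. We have $D_\bU I_N(\mu^*)=I_{s+\eta}(1)$. For $1\leq j\leq s+\eta$, the second character in (R3) for $I_j(1)$ is $\ab^{j-\eta}$. It is trivial only if $j=\eta=1$. So the minimal Jacquet module of the trivial representation appears once in that of $I_{s+\eta}(1)$, or twice if $\eta=1$. In the latter case the two copies come from $1$ and $\det$. Thus the trivial representation has multiplicity one, and $\cR_N(\bU)$ is the only factor of type $\bU$.

\emph{The orthogonal case.} Let $\dim T$ be the even one of $N$ and $N-1$. Then $D_\bT I_N(\mu)$ is a line, or a principal series of $\mathrm O(1,1)$ which is irreducible because $e\nmid s$. So exactly one factor is not small. It is the socle of $I_N(\mu)$, hence a quotient of $I_N(\mu^*)$. This gives the map.

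\emph{The other cases.} Lift $\chi$ to a character of finite order in characteristic zero. Let $M$ be the leading term of the standard intertwining operator $I_N(\mu^*)\to I_N(\mu)$ there. For $\dim T=N$, the spaces $D_\bT I_N$ are lines, trivialised integrally by integration over the open cell.

We use the functional equation of these Whittaker functionals (\cite[\S3]{KS}, \cite[Lemma 3.1]{Ik}, \cite{Sw}). It shows that $M$ acts on $D_\bT I_N$ by $c\,u_\bT$, with $c$ independent of $\bT$. Here $u_\bT$ is a root of unity times a power of $q^{1/2}$, multiplied by the Tate factor $\gamma(\frac{1-s}2,\chi\chi_\bT,\psi)$ when $\eta=-1$ and $s$ is odd. For ramified $\chi\chi_\bT$, this factor is an $\ell$-adic unit. Otherwise, with $\epsilon=\chi\chi_\bT(\varpi)=\pm1$, it is a unit times
$$\frac{1-\epsilon q^{(s-1)/2}}{1-\epsilon q^{-(s+1)/2}} .$$
Here $e$ is odd and $s<e$. So $u_\bT$ is a unit, except that it vanishes when $\bT$ is one of the $\bU$ (which requires $s=1$).

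Scale $M$ so that it is integral and non-zero modulo $\ell$. Then $c$ is a unit, since otherwise the reduction of $M$ would have small image. So the reduction is bijective on $D_\bT$ for all $\bT$ of dimension $N$ other than the $\bU$. A factor of its cokernel is therefore small, or has $D_\bU\neq0$ for some $\bU$ of dimension $N$. In the second case it is $\cR_N(\bU)$, because $D_\bU I_N$ is a line.
\end{proof}

\section{Modular theta correspondence}

\subsection{Reduced representations}

Assume $e\geq2$. In this subsection $\kappa$ may have either sign. A \emph{letter} is a character $\ab^x$ with $x\in a+\mathbb Z$. We identify it with the class of $x$ modulo $e$. It is \emph{self-dual} if its square is trivial. It is \emph{free} if it is not self-dual and differs from $a$ and $b$.

Let $\mathcal D$ consist of the free letters, and of the characters $[x,x+1]$ such that $x$ is self-dual, $x\not\equiv a,b$, and $x+1$ is free. Characters of the second kind exist only if $e\geq3$. An irreducible representation is \emph{reduced} if no element of $\mathcal D$ occurs in it.

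\begin{prop}\label{prop:der}
Let $\Delta\in\mathcal D$ and $d(\pi,\sigma)\neq0$. If $\Delta=[x,x+1]$, assume that $x+1$ does not occur in $\pi$. Let $k$ be maximal such that $\pi\hookrightarrow\Delta^k\rtimes\pi_0$ with $\pi_0$ irreducible.
\begin{enumerate}
\item[\textup{a)}] The integer $k$ is positive if and only if $\Delta$ occurs in $\pi$. The representation $\pi$ determines $(k,\pi_0)$ and is determined by it.
\item[\textup{b)}] The corresponding pair for $\sigma$ is $(k,\sigma_0)$, with the same $k$, and $d(\pi,\sigma)\leq d(\pi_0,\sigma_0)$.
\end{enumerate}
In particular, $\pi$ is reduced if and only if $\sigma$ is.
\end{prop}

\begin{proof}
The representation $\Delta^k$ is irreducible, since its segments are unlinked. For a), it suffices to prove the following claim. For $j\geq k$, the only subquotient of the form $\Delta^j\otimes *$ in the Jacquet modules of $\Delta^k\rtimes\pi_0$ is $\Delta^k\otimes\pi_0$, and it appears once.

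If $\Delta$ is a letter, it does not occur in $\pi_0$ and differs from its inverse. The claim then follows from the geometric lemma, as in \cite[\S6.3]{Tr}.

Let $\Delta=[x,x+1]$. Representations of general linear groups supported on $\{x,x+1\}$ are banal in the sense of \cite{MS}, so they are classified by multisegments as over $\mathbb C$ \cite[\S5]{MS}. In particular $\Delta^k\times\ab^{x+1}$ is irreducible. Also, the irreducible ones whose Jacquet modules never begin with $x+1$ are the $\Delta^i\times(\ab^x)^{i'}$. It follows that $x+1$ does not occur in $\pi_0$. Neither does $\Delta$, for otherwise $\pi_0$ would embed in some $\Delta\rtimes\pi_1$.

Consider a term of the geometric lemma which produces $\Delta^j\otimes *$. No part of $\Delta^k$ is dualised, since that would produce the letter $-x-1\notin\{x,x+1\}$. The part of $\Delta^k$ which is kept contains $x$ at least as often as $x+1$. So the part coming from $\pi_0$ contains $x+1$ at least as often as $x$. It is thus a power of $\Delta$, hence empty. This proves the claim.

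For b) we argue as in \cite{GT}, treating letters first. By Frobenius reciprocity, $\Hom(\omega,\pi\otimes\sigma)$ embeds in $\Hom(\mathfrak r(\omega),\Delta^k\otimes\pi_0\otimes\sigma)$. Since $a$ is not in the support of $\Delta$, only the bottom piece of Kudla's filtration contributes. Casselman duality then gives
\begin{equation}\label{eq:der}
\Hom(\omega,\pi\otimes\sigma)\hookrightarrow\Hom\bigl(\Delta^k\otimes\Theta(\pi_0),\mathfrak r(\sigma)\bigr).
\end{equation}
So the integer attached to $\sigma$ is at least $k$. Since $b$ is not in the support either, the two integers are equal by symmetry. By the claim for $\sigma$, the right-hand side of \eqref{eq:der} has dimension at most $d(\pi_0,\sigma_0)$.
\end{proof}

\begin{lem}\label{lem:red}
Let $\pi$ be reduced, let $\{c,c'\}=\{a,b\}$, and let $1\leq j<e$. If $[c-j,c-1]$ occurs in $\pi$, then $c-j\equiv c'\pmod e$.
\end{lem}

\begin{proof}
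Put $x=c-j$, so that $x\not\equiv c$. Suppose $x\not\equiv c'$. As $x$ is not free, it is self-dual. If $j=1$, then $x=-c'$, so $x\equiv c'$, a contradiction. Hence $j\geq2$ and $e\geq3$.

The letter $x+1$ is then not self-dual, and it differs from $c$. It also differs from $c'$, since otherwise $x\equiv-c$, and so $x\equiv c$. Therefore $[x,x+1]\in\mathcal D$ occurs in $\pi$, a contradiction.
\end{proof}

\subsection{Quotients of the degenerate principal series}

Until the end of Section 3.3, assume that $\kappa\geq0$ is normalised as in the introduction, that $n\geq2$, and that $\ell\nmid\gcd(A,B)$. Write $I=I_n(\mu_\bV)$, and drop the index $n$ from $\cR_n$. Let
$$t=\text{the least positive integer with }e\mid\kappa+t .$$
Thus $\ell\mid A$ means $t\leq\varrho$. Also, $\ell\mid B$ means that the interval $(\kappa,m]$, which contains $n-\eta$ integers, contains a multiple of $f$.

\begin{lem}\label{lem:num}
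\begin{enumerate}
\item[\textup{a)}] We have $\lfloor n/2\rfloor<e$ and $n-\eta<2e$. In particular $e\geq2$.
\item[\textup{b)}] If $t\leq\lfloor n/2\rfloor$, then $f=2e$, $\kappa\equiv e-t\pmod{2e}$ and $n-\eta<e+t$.
\item[\textup{c)}] If $\kappa>0$ and $\bV^c$ exists, then $r(V^c)<t$.
\item[\textup{d)}] If $f\leq n-\eta$, then $f=e$ and $t>\varrho$.
\end{enumerate}
\end{lem}

\begin{proof}
a) If $\ell\nmid A$, then $\varrho<t\leq e$. If $\ell\nmid B$, then $n-\eta<f\leq2e$. This gives $n<2e$, unless $\eta=1$ and $n=f=2e$. In that case $f$ would divide $m+1$, which is odd. Finally, $n<2e$ implies $n-\eta<2e$, since $n$ is even when $\eta=-1$.

b) Here $\ell\nmid B$ and $\kappa+t\leq m$. So $f\nmid\kappa+t$, whence $f=2e$ and $f\mid\kappa+t+e$. It follows that $\kappa+t+e>m$.

c) We have $\dim V^c=n-\eta-\kappa$, so $r(V^c)\leq\lfloor n/2\rfloor$. If $t\leq\lfloor n/2\rfloor$, then a) and b) give $\kappa=e-t$ and $\dim V^c<2t$.

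d) Here $\ell\mid B$, so $\ell\nmid A$; and $f<2e$ by a).
\end{proof}

\begin{prop}\label{prop:I}
If $\pi$ is reduced, then $h(I)\leq\delta_{\pi,\pi'}$.
\end{prop}

\begin{proof}
We may assume $\pi$ is on the boundary. By \eqref{eq:bd} and Lemma \ref{lem:red}, it is so at $j=t$. Hence $t\leq r(W)<e$ and
$$\pi\hookrightarrow\nu\rtimes\tau,\qquad\nu=[b-t,b-1].$$
Put $s=e-t$. By Lemma \ref{lem:num} b), Proposition \ref{prop:M} applies with $N=n$ and $\mu=\mu_\bV$.

The data $\bU$ of that proposition have $r(U)<t$. In Kudla's filtration for $\omega_{W,\bU}$, the role of $a$ is played by the letter $b$, which is not in the support of $\nu$. So only $J^t$ could map to $\nu\otimes\tau$, and this piece is absent. Thus $\pi$ does not lift to $\bU$. Consequently $h(I)\leq h(I_n(\mu_\bV^*))$.

It remains to see that $\pi$ is not on the boundary of $I_n(\mu_\bV^*)$. If it were, Lemma \ref{lem:red} would show that $[a-s,a-1]$ occurs in $\pi$. The letters of $\nu$ are $a,\dots,a+t-1$. This set is stable under inversion and disjoint from $\{a-s,\dots,a-1\}$. By the geometric lemma, $[a-s,a-1]$ must come entirely from $\tau$. Then $r(W)\geq t+s=e$, a contradiction.
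\end{proof}

\subsection{From $I$ to $\cR(\bV)$}

Suppose the complement $\bV'=\bV^c$ exists. Its dimension is $m'=n-\eta-\kappa$.

\begin{prop}\label{prop:Kstr}
There is a submodule $K\subset\cR(\bV')$ such that $K^\perp/\cR(\bV)\simeq\cR(\bV')/K$. It is a direct sum of at most two irreducible modules $\cR(\bU)$, where the $\bU$ are distinct, congruent to $\bV'$, and of dimension $u=m'-e$. If $K\neq0$, then $f=e$ and $t>\varrho$.
\end{prop}

\begin{proof}
If $\kappa=0$, take $K=\cR(\bV)\cap\cR(\bV')$. It is small by (R2), and $K^\perp=\cR(\bV)+\cR(\bV')$.

Let $\kappa>0$, so that $m'\leq n$, and let $L$ be an irreducible quotient of $\cR(\bV')$. We apply Lemma \ref{lem:stable} to the quotient $L\otimes1$ of $\omega_{\HH^n,\bV'}$. The trivial representation of $U(V')$ is on the relevant boundary at $j$ only if $\ab^n=\ab^{m'-j+\eta}$, that is, only if $e\mid\kappa+j$. This is excluded by Lemma \ref{lem:num} c). So $D_{\bV'}L\neq0$. Since $D_{\bV'}\cR(\bV')$ is a line, the kernel $K$ of $\cR(\bV')\to L$ is zero or has rank less than $m'$. In particular it is small. By Proposition \ref{prop:compl}, $K^\perp/\cR(\bV)\simeq L^\dagger\simeq L$.

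Assume $K\neq0$. In both cases, Lemma \ref{lem:types} shows that every type of a composition factor of $K$ is congruent to $\bV'$. Its dimension is less than $m'$, and $m'<2e$. By Lemma \ref{lem:num} d), $f=e$ and $t>\varrho$, and every factor of $K$ has rank $u=m'-e<e$.

Let $\Sigma\subset I_n(\mu_{\bV'})$ be the sum of the $\cR(\bU)$ over all $\bU$ of dimension $u$ congruent to $\bV'$. There are at most two of them. They are irreducible by Lemma \ref{lem:types}, and they have different types. By (R1), $D_\bT K\subset D_\bT\Sigma$ for every $\bT$ of dimension $u$. So the quotient $(K+\Sigma)/\Sigma$ of $K$ has no factor of rank $u$, and is therefore zero. Thus $K\subset\Sigma$.
\end{proof}

\begin{prop}\label{prop:R}
If $\pi$ and $\pi'$ are reduced and lift to $\bV$, then $h(\cR(\bV))\leq\delta_{\pi,\pi'}$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:I}, it suffices to prove $h(\cR(\bV))\leq h(I)$. We may assume that $\bV'$ exists. By Lemma \ref{lem:cons}, neither $\pi$ nor $\pi'$ lifts to $\bV'$. So $\Ext^1(\cR(\bV'),\Pi)=0$ by Lemma \ref{lem:K}, and
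\begin{equation}\label{eq:main}
h(\cR(\bV))\leq h(K^\perp)+\dim\Ext^1(\cR(\bV')/K,\Pi)\leq h(K^\perp)+h(K).
\end{equation}
Note that $I/K^\perp\simeq K^\dagger\simeq K$.

Suppose first that neither $\pi$ nor $\pi'$ lifts to any $\bU$ appearing in $K$. Then $h(K)=0$ and $\Ext^1(K,\Pi)=0$. So $h(K^\perp)\leq h(I)$, and we are done.

Otherwise, say $\pi$ lifts to $\bU^+$; the case of $\pi'$ is symmetric. Since $h(K)\leq h(I)$, it suffices by \eqref{eq:main} to show that $h(K^\perp)=0$. Put $J^+=\cR(\bU^+)^\perp=\cR((\bU^+)^c)$. By Lemma \ref{lem:cons}, $h(J^+)=0$. This settles the case $K=\cR(\bU^+)$.

Now let $K=\cR(\bU^+)\oplus\cR(\bU^-)$, and define $J^-$ in the same way. Then $K^\perp=J^+\cap J^-$ and $J^+/K^\perp\simeq\cR(\bU^-)$. The data $\bU^\pm$ lie in opposite towers, so $\pi$ does not lift to $\bU^-$. If $\pi'$ does not lift to $\bU^-$ either, Lemma \ref{lem:K} gives $h(K^\perp)\leq h(J^+)=0$.

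There remains the case where $\pi'$ lifts to $\bU^-$. Then $h(J^-)=0$ as well. The exact sequence
$$0\to K^\perp\to J^+\oplus J^-\to I\to0$$
embeds $\Hom(K^\perp,\Pi)$ in $\Ext^1(I,\Pi)$. Since $t>\varrho$, Lemma \ref{lem:red} shows that neither $\pi$ nor $\pi'$ is on the boundary. By Lemma \ref{lem:K},
$$\Ext^1(I,\Pi)\hookrightarrow\Ext^1(C_c^\infty(G),\Pi)=\Ext^1_G(\pi',\pi).$$
We finish by checking the hypotheses of Lemma \ref{lem:ext}.

As $u\geq0$ and $n-\eta<2e$, we have $\kappa<e$. So $e-\kappa=t>\varrho$, and $u\leq n-\eta-2\kappa-\varrho-1$. Also $r(W)\geq\lceil n/2\rceil-1-\eta$. Hence $u\leq r(W)-2$ if $\kappa>0$, and $u\leq r(W)-1$ if $\kappa=0$. In the latter case $W$ is not orthogonal. So $u\leq r(W)-k_0$.

Finally, let $\pi\otimes\sigma$ be an irreducible quotient of $\omega_{W,\bU^+}$. We have $\chi_{\bU^+}=\chi_\bV\ab^{e/2}$, a quadratic twist of $\chi_\bV$. After this twist, the letters $a,b$ of the pair $(W,\bU^+)$ are the letters $b,a$ of $(W,\bV)$. So $\pi$ is reduced for the new pair, and so is $\sigma$ by Proposition \ref{prop:der}. For the new pair, with $U^+$ as the smaller space, the invariant $\kappa$ becomes $\kappa+e$, so $t$ is unchanged. Since $r(U^+)<t$, Lemma \ref{lem:red} shows that $\sigma$ is not on the boundary. By Lemma \ref{lem:stable}, $D_{\bU^+}\pi\neq0$. Likewise $D_{\bU^-}\pi'\neq0$.
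\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

Statement (Fin) is Proposition \ref{prop:fin}. We prove $S(\pi,\pi')\leq\delta_{\pi,\pi'}$ by induction on $n$. The case $n\leq1$ is Lemma \ref{lem:n1}. Let $n\geq2$ and $S(\pi,\pi')\neq0$.

If $\pi$ is reduced, so is $\pi'$ by Proposition \ref{prop:der}. We conclude by \eqref{eq:S} and Proposition \ref{prop:R}.

Otherwise choose $\Delta\in\mathcal D$ occurring in $\pi$, taking a letter if possible. By Proposition \ref{prop:der}, $\pi$ and $\pi'$ have the same $k>0$, and
$$S(\pi,\pi')\leq S(\pi_0,\pi_0').$$
The right-hand side refers to a pair $(W-\HH^j,V-\HH^j)$ with $j>0$. This pair has the same $\kappa$, and its integers $A$ and $B$ divide the original ones. By induction, $S(\pi_0,\pi_0')\leq\delta_{\pi_0,\pi_0'}=\delta_{\pi,\pi'}$. \qed

\section{Counter-examples}

\subsection{Going up in both towers}

\begin{lem}\label{lem:up}
If the correspondence fails for $(W,V)$, it fails for $(W\oplus\HH,V\oplus\HH)$.
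\end{lem}

\begin{proof}
A failure involves finitely many irreducible $\pi$ and $\sigma$. Choose an unramified character $\rho$ which occurs in none of them and differs from $\rho^{-1}$, $\ab^a$ and $\ab^b$. By the geometric lemma, $\rho\rtimes\pi$ has an irreducible socle $\tilde\pi$. It determines $\pi$, and it is the only composition factor in which $\rho$ occurs. Define $\tilde\sigma$ in the same way.

Let $\tilde\omega$ be the Weil representation of the larger pair. On the piece $J^0$ of $\mathfrak r_1(\tilde\omega)$, the group $\GL_1$ acts by $\ab^a\neq\rho$. Hence
$$\Hom(\tilde\omega,(\rho\rtimes\pi)\otimes\tilde\sigma)=\Hom(J^1,\rho\otimes\pi\otimes\tilde\sigma)=\Hom(\omega,\pi\otimes\sigma).$$
A non-zero map in the first space has image $Y\otimes\tilde\sigma$ with $Y\subset\rho\rtimes\pi$. By the same computation for $H$, the character $\rho$ occurs in every irreducible quotient of $Y$. So $Y=\tilde\pi$, and $d(\tilde\pi,\tilde\sigma)=d(\pi,\sigma)$.
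\end{proof}

Assume now the hypotheses of Theorem \ref{thm2}. They imply $f\geq2$. Let $t\leq e$ again be the least positive integer with $e\mid\kappa+t$. In each of the two cases below, we first lower $n$ and $m$ using Lemma \ref{lem:up}. We then construct $\sigma$ such that $\Theta(\sigma)$ has a decomposable quotient, contradicting (Irr). We write
$$W=W_0\oplus\HH^t,\qquad n_0=\dim W_0,\qquad N=n-t,\qquad I_N=I_N(\mu_\bV).$$
For an irreducible representation $\tau$ of $G_0$ and a $G\times G_0$-module $Y$, put $\Phi(Y)=(Y\otimes\tau)_{G_0}$.

\subsection{The case $f\mid\kappa+t$}

Since we excluded $f=e\mid\kappa$, we have $\kappa\geq1$ and $t<f$. As $\ell\mid A$, we have $t\leq\lfloor n/2\rfloor$. So we may assume $n_0\in\{0,1\}$. Then $\Phi$ is exact. If $W$ is symplectic and $m$ is even, choose $V$ with $\chi_\bV$ ramified. Otherwise choose any $\bV$.

There are two complementary data $\bV^\pm$ of dimension $N-\eta=m-\kappa-t$ which are congruent to $\bV$. Put $K=\cR_N(\bV^+)\cap\cR_N(\bV^-)$. Consider the modules
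$$I_N/\cR_N(\bV),\qquad K,\qquad I_{n_0}(\mu_\bV)/\cR_{n_0}(\bV^\pm)\quad(\text{the last if }n_0=1).$$
The first and last are described by Proposition \ref{prop:compl}, in terms of data of dimensions $n_0-\eta-\kappa$ and $n_0-\eta-t$. By (R1) and (R2), a type of $K$ is congruent to $\bV$ and has dimension at most $N-\eta-f$.

All these dimensions are at most $n_0-\eta-1\leq0$. In the symplectic case, dimension $0$ is excluded by parity or by our choice of $\chi_\bV$. So these modules vanish, except that they may be characters when $G_0=U(1)$. In that case $G_0$ has infinitely many characters, and we choose $\tau$ to avoid the finitely many which arise in this way. Otherwise we take $\tau=1$.

Since $I_N/(\cR_N(\bV^+)+\cR_N(\bV^-))\simeq K^\dagger$, we obtain
$$\Phi(\cR_N(\bV))=\Phi(I_N)=\Phi(\cR_N(\bV^+))\oplus\Phi(\cR_N(\bV^-)).$$
Both summands are non-zero, because restriction of functions maps $\cR_N(\bV^\pm)$ onto $\cR_{n_0}(\bV^\pm)$. By Lemma \ref{lem:n1}, the lift $\sigma$ of $\tau$ to $\bV$ is irreducible, and so the left-hand side is $\Theta(\sigma)$. Thus $\Theta(\sigma)$ is decomposable.

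\subsection{The case $f\nmid\kappa+t$}

Now $f=2e$, and the first multiple of $f$ exceeding $\kappa$ is $\kappa+t+e$. Since $\ell\mid B$, the integer $u=m-\kappa-t-e$ is non-negative. We may assume $u\in\{0,1\}$; note that $u=0$ if $\eta=1$. Put $s=e-t$. Then
$$n_0=u+\eta+s,\qquad N=u+\eta+e .$$
We have $0\leq n_0\leq s+1$, since $n_0$ is even when $\eta=-1$. So we can choose $W_0$ anisotropic or with $r(W_0)<s$.

Choose a datum $\bU$ of dimension $u$, and put $\bV=\bU\oplus\HH^{(\kappa+t+e)/2}$. It is congruent to $\bU$, and $r(V)$ is a positive multiple of $e$. Let $\xi$ be a character of $U(U)$ with a non-zero lift $\tau$ to $W_0$. By Lemma \ref{lem:n1}, $\tau$ and $\cR_N(\pm\bU)$ are irreducible, and the lift of $\tau$ back to $\bU$ is $\xi$. The representation $\tau$ also lifts to $\bV$. Let $\sigma$ be an irreducible quotient of that lift, and put $\Xi=\Ind_{P_t}^G(\mu_\bV\otimes\tau)$.

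\paragraph{Step 1: $\Phi(I_N)\simeq\Xi$.} Since $U$ is anisotropic, the only character of $\GL_1$ which can occur in $\tau$ is the letter $a$ of the pair $(W_0,\bV)$. That pair has invariant $\kappa+2t$. By \eqref{eq:bd}, $\tau$ can be on the boundary of $I_{n_0}(\mu_\bV)$ at $j$ only if $j\equiv-\kappa-2t\equiv s\pmod e$. Our choice of $W_0$ excludes this. So the piece $j=0$ of \eqref{eq:filt} gives a surjection $\Xi\to\Phi(I_N)$.

As $r(V)\geq e\geq n_0$, we have $\cR_{n_0}(\bV)=I_{n_0}(\mu_\bV)$. Contraction over $\sigma$ gives a map from this space to $\tau\otimes\tau^\vee$, necessarily non-zero on $C_c^\infty(G_0)$. Restricting functions and inducing, we get
$$\Lambda:I_N\to\Ind_{P_t}^G\bigl(\mu_\bV\otimes I_{n_0}(\mu_\bV)\bigr)\to\Xi\otimes\tau^\vee .$$
Up to a scalar, the resulting map $\Phi(I_N)\to\Xi$ is inverse to the surjection above.

\paragraph{Step 2: $\Xi$ is a quotient of $\Theta(\sigma)$.} By construction, the restriction of $\Lambda$ to $\cR_N(\bV)$ factors through $\Theta(\sigma)\otimes\tau^\vee$. So it suffices to show $\Phi(I_N/\cR_N(\bV))=0$. This is clear if $r(V)\geq N$. Otherwise $r(V)=e$ and $u+\eta=1$. Then $\bV^c$ has dimension $u$ and lies in the tower opposite to $\bU$. The quotient $I_N/\cR_N(\bV)$ is the irreducible module $\cR_N(\bV^c)$. By Lemma \ref{lem:cons}, $\tau$ does not lift to $\bV^c$, which gives the vanishing.

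\paragraph{Step 3: $\Xi$ is decomposable.} Since $\ab^u=\ab^{N-\eta}$, multiplication of functions followed by integration over $P_N\backslash G_N$ is a perfect pairing between $I_N$ and $I_N(\mu_{-\bU})$. The products of elements of $\cR_N(\bU)$ and $\cR_N(-\bU)$ span $\cR_N(\HH^u)$. This space contains the function equal to $1$ on the standard special maximal compact subgroup, which comes from the characteristic function of a lattice.

Up to a power of $p$, the integral of that function is the number of Lagrangians in the corresponding residual space. This number is a product of factors $1+q^i$, with $i$ odd when $E/F$ is unramified. It is prime to $\ell$ because $f=2e$. So the pairing is non-zero, hence perfect, on the irreducible modules $\cR_N(\pm\bU)$. Therefore $\cR_N(\bU)$ is a direct summand of $I_N$.

By Step 1, $\Phi(\cR_N(\bU))$ is a direct summand of $\Xi$. This summand is the lift of $\xi$ to $W$. By Kudla's filtration its Jacquet module along $P_t$ is irreducible, whereas that of $\Xi$ has length at least two. So the summand is non-zero and proper. This completes the proof of Theorem \ref{thm2}. \qed

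\appendix
\section{Finite length of theta lifts}

\begin{prop}\label{prop:fin}
For every dual pair as in the introduction, in either order, and every irreducible $\pi$, the representation $\Theta(\pi)$ has finite length.
\end{prop}

\begin{proof}
If $H$ is metaplectic, then $p\neq2$ and this is proved in \cite[Appendix B.1]{Tr}. Otherwise we refine the doubling argument of \cite[Appendix B.2]{Tr}. We use two results of \cite[\S1]{DHKM}: parabolic induction preserves finite generation, and submodules of finitely generated smooth $R[H]$-modules are finitely generated.

Double the group $H$, obtaining $\cR\subset I$. Contraction over $\pi$ gives a surjection $\cR\twoheadrightarrow\Theta(\pi)\otimes\Theta'$, where $\Theta'$ is the MVW twist of $\Theta(\pi)$. Let $C\subset H$ be an open pro-$p$ subgroup. By \eqref{eq:filt}, $I^{C\times1}$ is finitely generated under the second copy of $H$. So the same holds for $\cR^{C\times1}$ and for $\Theta(\pi)^C\otimes\Theta'$.

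If $\Theta(\pi)\neq0$, it follows that each $\Theta(\pi)^C$ is finite-dimensional and that $\Theta'$ is finitely generated. Thus $\Theta(\pi)$ is admissible and finitely generated, so it has finite length \cite[II.5.10]{Vi}.
\end{proof}

\end{document}
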